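\documentclass[11pt, reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\fp}{\mathfrak{p}}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
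\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\Abr}{\Aut^{\mathrm{br}}}

\begin{document}
\title[Twisted modules and the reconstruction problem]{Twisted modules, cores of modular categories and the reconstruction problem for lattice orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cC$ be a modular category with positive dimensions and let $(\cA,\Gamma)$ be its core. We prove that $\cC$ is the module category of a positive strongly rational vertex operator algebra if and only if $\cA$ is the module category of one whose automorphisms induce $\Gamma$. We then determine the modular categories of all extensions of finite orbifolds of lattice vertex operator algebras. They are those whose core is the discriminant form of a positive definite even lattice, with $\Gamma$ induced by isometries of the lattice. When $\Gamma$ has odd order, we show that this holds exactly when some explicit parity invariants vanish. As applications, every positive modular category of odd dimension $p^aq^b$ is realized by a strongly rational vertex operator algebra, while an explicit integral, solvable, unitary modular category of dimension $(39\cdot233)^2$ is not realized by any extension of any finite orbifold of a lattice vertex operator algebra.
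\end{abstract}

\maketitle

\section{Introduction}
Twisted modules govern the representation theory of orbifolds. Dong, Li and Mason classified them by twisted Zhu algebras \cite{DLM98}. For commuting automorphisms, Y.~Zhu \cite{Z24} constructed their tensor products from bimodules over these algebras and extended the fusion rules theorem of \cite{FZ92} to them. The general structure is now known. If $V$ is strongly rational and $K$ is a finite automorphism group, then $V^K$ is strongly rational, by Carnahan and Miyamoto \cite{CM16} for solvable $K$ and by Riesen \cite{R26} and McRae \cite{Mc21b} in general. The twisted modules form a braided $K$-crossed category whose equivariantization is the module category of $V^K$ \cite{K02,Mc21a,X26}.

These results describe the twisted fusion rules of a given $V$. The inverse problem asks which twisted fusion rules, and which modular categories, actually occur. It is part of the reconstruction conjecture, according to which every unitary modular category comes from a strongly rational vertex operator algebra; see \cite{EG22}. Pointed categories come from lattices. Evans and Gannon realized the twisted doubles of finite groups by orbifolds of holomorphic theories \cite{EG22}. Categories of Tambara--Yamagami type were obtained from $\Z/2$-orbifolds of lattice theories in \cite{Bi18,EG23,GLM24}. By a theorem of Natale \cite{Na18}, every integral weakly group-theoretical modular category is obtained from a pointed one by gauging a finite group. It is therefore natural to expect that orbifolds and extensions of lattice vertex operator algebras realize all of them. We show that this is false, and we find the exact condition.

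Our first aim is a general realization theorem. Drinfeld, Gelaki, Nikshych and Ostrik \cite{DGNO10} attach to a modular category $\cC$ its \emph{core} $(\cA,\Gamma)$. Here $\cA$ is what remains after condensing a maximal Tannakian subcategory $\Rep G$, and $\Gamma$ is the image of $G$ in the group of braided autoequivalences of $\cA$. The core forgets the kernel of the action of $G$ and all the cohomological data needed to recover $\cC$. We prove in Theorem \ref{thm:core} that none of the forgotten data matters: \emph{$\cC$ is realized by a positive strongly rational vertex operator algebra if and only if $\cA$ is realized by one whose automorphisms induce $\Gamma$.} The theorem of Evans and Gannon is the case of a trivial core.

Our second aim is to settle the inverse problem for lattice orbifolds. We say that $W$ is \emph{of lattice type} if it is a simple conformal extension, of CFT type, of some $V_L^K$. The lattice $L$, the finite group $K$ and the central charge are arbitrary. Theorem \ref{thm:lattice} states that \emph{$\cC$ is realized by such a $W$ if and only if its core is the discriminant form of a positive definite even lattice whose isometries induce $\Gamma$.} In Theorem \ref{thm:odd} we solve this lattice problem for all $\Gamma$ of odd order. The answer is given by invariants $\nu_m\in\Z/2$, indexed by certain odd integers $m=39,55,\dots$. They vanish for every category of odd dimension $p^aq^b$, so these categories are all realized. They do not vanish for the category obtained by gauging the rotation of order $39$ of the anisotropic plane over $\F_{233}$. This category is therefore not of lattice type (Theorem \ref{thm:example}). To our knowledge it is the first weakly group-theoretical example with integral central charge.

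We do not decide the reconstruction conjecture. Whether some other vertex operator algebra realizes this example remains open. For $\Gamma$ of even order, we reduce the problem for lattice orbifolds to a problem on lattices and give necessary conditions, but no numerical solution.

Two ingredients come from earlier work. Killing a cohomology class by passing to a finite extension of the group is used in \cite{EG22}, and in \cite{WWW18} in physics. Section \ref{sec:arith} is a computation with equivariant Witt groups in the tradition of \cite{ACH77,Ba84,BT20}.

The paper is arranged as follows. Section \ref{sec:prelim} collects the results we quote. Section \ref{sec:realize} proves the realization theorem, and Section \ref{sec:lattice} treats lattice orbifolds. Section \ref{sec:arith} constructs the invariants $\nu_m$ and gives the applications. Two elementary lemmas are proved in the Appendix.

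\section{Preliminaries}\label{sec:prelim}
All fusion categories are over $\C$, and $\dim$ denotes Frobenius--Perron dimension. The groups $G,H,K,N,\Gamma$ are finite.

\subsection{Crossed extensions and cores}
A modular category is \emph{positive} if its simple objects have positive categorical dimensions. A braided fusion category has at most one ribbon structure with this property, and it has one if its dimension is an integer \cite{ENO05}. So braided equivalences between positive modular categories are ribbon equivalences. We use three groups of standard facts.

\smallskip\noindent
\textbf{(C1) \'Etale algebras} \cite[\S3]{DMNO13}, \cite{KO02}. Let $\cE$ be a nondegenerate braided fusion category. A \emph{connected \'etale algebra} in $\cE$ is a separable commutative algebra $B$ with $\Hom(\one,B)=\C$. Its category $\cE_B^0$ of local modules is nondegenerate, of dimension $\dim\cE/(\dim B)^2$. If $B'\subseteq B$ is an \'etale subalgebra, then $B$ is connected \'etale in $\cE^0_{B'}$ and $\cE_B^0\simeq(\cE_{B'}^0)_B^0$. A braided tensor functor from $\cE$ to a braided fusion category is fully faithful, so it is an equivalence if the dimensions agree. If $\cE$ is positive, separability of a connected commutative algebra is equivalent to nondegeneracy of the pairing $B\otimes B\to B\to\one$. In that case the largest subobject $B\cap\mathcal D$ lying in a fusion subcategory $\mathcal D$ is again connected \'etale.

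\smallskip\noindent
\textbf{(C2) Equivariantization} \cite[\S4]{DGNO10}. A \emph{$G$-crossed extension} of a nondegenerate $\cA$ is a braided $G$-crossed fusion category $\cX=\bigoplus_{g}\cX_g$ with $\cX_1=\cA$ and all $\cX_g\ne0$. Its equivariantization $\cX^G$ is nondegenerate of dimension $|G|^2\dim\cA$. It contains $\Rep G$, with centralizer $\cA^G$. The double braiding of $x\in\Rep G$ with an object of degree $g$ is given by the action of $g$ on $x$. Conversely, a nondegenerate $\cC$ containing a Tannakian subcategory $\Rep G$ is $\cX^G$, where $\cX$ is the category of $\Fun(G)$-modules and $\cA=\cC^0_{\Fun(G)}$.

A homomorphism $f\colon K\to G$ gives a $K$-crossed extension $f^*\cX=\bigoplus_{k}\cX_{f(k)}$. For a subgroup we write $\cX|_H$. The connected \'etale algebras in $\Rep G$ are the algebras $\Fun(G/H)$, and
\begin{equation}\label{eq:subgroup}
(\cX^G)^0_{\Fun(G/H)}\simeq(\cX|_H)^H.
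\end{equation}
If $H$ is normal, the action of $G/H$ on the left by algebra automorphisms corresponds to the action on the right inherited from $\cX$.

\smallskip\noindent
\textbf{(C3) Classification} \cite[Theorem 7.12]{ENO10}, \cite{DN13}. The $G$-crossed extensions of $\cA$ correspond, compatibly with pullback, to homotopy classes of based maps from $BG$ to a connected space $B\mathrm{Pic}(\cA)$. Its nonzero homotopy groups are the finite group $\pi_1=\Abr(\cA)$ of classes of braided autoequivalences, the finite group $\pi_2=\mathrm{Inv}(\cA)$ of invertible objects, and $\pi_3=\C^\times$. The map $G\to\pi_1$ is the action of $G$ on $\cA$. In particular, $G$-crossed extensions of $\mathrm{Vec}$ are classified by $H^3(G,\C^\times)$. Taking the degreewise product with one of them twists an extension by the corresponding class.

\begin{definition}
Let $\cC$ be nondegenerate. Choose a maximal Tannakian subcategory $\Rep G$, put $\cA=\cC^0_{\Fun(G)}$, and let $\Gamma$ be the image of $G$ in $\Abr(\cA)$. The pair $(\cA,\Gamma)$ is the \emph{core} of $\cC$.
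\end{definition}

Up to equivalence, the pair $(\cA,\Gamma)$ does not depend on the choice made \cite[Theorem 5.9]{DGNO10}.

\subsection{Twisted modules and orbifolds}
A vertex operator algebra $V$ is \emph{strongly rational} if it is simple, self-contragredient, of CFT type, rational and $C_2$-cofinite. Its module category $\Rep V$ is then modular \cite{H08}. We call $V$ \emph{positive} if every irreducible module other than $V$ has positive conformal weight. In that case $\Rep V$ is positive \cite{DJX13}. For $h\in\Aut(V)$, the module $M\circ h$ is $M$ with vertex operators $Y_M(h^{-1}a,z)$. This defines a homomorphism $\Aut(V)\to\Abr(\Rep V)$. Elements of its image are said to be \emph{induced by automorphisms}.

\begin{theorem}[\cite{R26,Mc21b,Mc21a}]\label{thm:orb}
Let $V$ be strongly rational and $K\le\Aut(V)$ finite. Then $V^K$ is strongly rational. The modules over the algebra $V$ in $\Rep V^K$ are the direct sums of twisted modules for elements of $K$. They form a $K$-crossed extension $\cY(V,K)$ of $\Rep V$ on which $h\in K$ acts by $M\mapsto M\circ h$, and $\Rep V^K\simeq\cY(V,K)^K$.
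\end{theorem}

This construction is compatible with subgroups and tensor products, by \cite{CKM24,CKM22}:
\begin{equation}\label{eq:compat}
\cY(V,H)\simeq\cY(V,K)|_H,\qquad \cY(V\otimes V',K\times K')\simeq\cY(V,K)\boxtimes\cY(V',K').
\end{equation}

\begin{theorem}[\cite{KO02,HKL15,CKM24}]\label{thm:ext}
Let $U$ be positive and strongly rational. The simple conformal extensions $W\supseteq U$ of CFT type correspond to the connected \'etale algebras $B$ in $\Rep U$. Every such $W$ is positive and strongly rational. There is a braided equivalence $\Rep W\simeq(\Rep U)_B^0$, compatible with the automorphisms of $B$.
\end{theorem}

\subsection{Metric groups and lattices}
A \emph{$\Gamma$-metric group} is a finite abelian group $A$ with a nondegenerate quadratic form $q\colon A\to\Q/\Z$ and an action of $\Gamma$ by isometries. If $I\subseteq A$ is an invariant subgroup with $q|_I=0$, the $\Gamma$-metric group $I^\perp/I$ is a \emph{reduction} of $A$. We call $A$ \emph{anisotropic} if the only such $I$ is $0$. The Gauss sum
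\[
\tau(A)=|A|^{-1/2}\sum_{x\in A}e^{2\pi iq(x)}
\]
is multiplicative in orthogonal sums and unchanged by reduction. We write $\cC(A)$ for the pointed modular category of $(A,q)$. One has $\Abr(\cC(A))=O(A,q)$. The connected \'etale algebras in $\cC(A)$ are the group algebras $\C[I]$ of isotropic subgroups, with local modules $\cC(I^\perp/I)$.

\begin{lemma}\label{lem:pointedcore}
Let $\cX$ be a $G$-crossed extension of $\cC(A)$. The core of $\cX^G$ consists of $\cC(A_0)$ and the image of $G$ in $O(A_0)$, where $A_0$ is an anisotropic reduction of the $G$-metric group $A$.
\end{lemma}
\begin{proof}
A Tannakian subcategory containing $\Rep G$ lies in $\cC(A)^G$. So it is the equivariantization of the subcategory supported on an invariant subgroup $I$ \cite[\S4]{DGNO10}. Such a subcategory is Tannakian exactly when $q|_I=0$. Take $I$ maximal with this property. The regular algebra $R$ of the resulting subcategory contains $\Fun(G)$ and becomes $\C[I]$ in $\cC(A)$. Hence its local modules form $\cC(I^\perp/I)$. An automorphism of $R$ restricts to some $g\in G$ on $\Fun(G)$, and every $g$ occurs. It moves the support $x+I$ of a simple local module to $gx+I$.
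\end{proof}

By a \emph{lattice} we always mean a positive definite even lattice $L$. Its discriminant form is $D(L)=L^*/L$ with $q(x)=(x,x)/2$. Milgram's formula reads
\begin{equation}\label{eq:milgram}
\tau(D(L))=e^{2\pi i\,\mathrm{rank}(L)/8}.
\end{equation}
The algebra $V_L$ is positive and strongly rational, and $\Rep V_L\simeq\cC(D(L))$. The groups $\Aut(V_L)$ and $O(L)$ have the same image in $O(D(L))$ \cite{DN99}. Every irreducible twisted $V_L$-module other than $V_L$ has positive conformal weight \cite{BK04}, so every finite orbifold $V_L^K$ is positive.

\begin{definition}
A $\Gamma$-metric group $A$ is \emph{definite} if there are a lattice $L$ and an isometry $A\cong D(L)$ under which each element of $\Gamma$ acts as the map induced by some isometry of $L$.
\end{definition}

We do not require that $\Gamma$ itself act on $L$.

\begin{lemma}\label{lem:closure}
Metric groups with trivial action are definite. Orthogonal sums and reductions of definite $\Gamma$-metric groups are definite. If $H\le\Gamma$ and $A$ is a definite $H$-metric group, then $\Ind_H^\Gamma A$ is definite.
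\end{lemma}
\begin{proof}
The first statement is \cite[Corollary 1.10.2]{Ni79}. For sums, use the sum of the lattices. An invariant isotropic $I\subseteq D(L)$ defines an overlattice with discriminant form $I^\perp/I$, and the chosen isometries of $L$ preserve it. Finally, $\Gamma$ acts on $\Ind_H^\Gamma A=A^{\oplus[\Gamma:H]}$ by permutations of the summands composed with elements of $H$. These maps lift to $L^{\oplus[\Gamma:H]}$.
\end{proof}

\section{Realizing crossed extensions by twisted modules}\label{sec:realize}
Suppose that an abstract crossed extension acts on $\Rep V$ by autoequivalences that are induced by automorphisms. It need not be a category of twisted $V$-modules. We show that the discrepancy disappears on a finite cover of the group. We then realize the cover by an orbifold, and return to the original group by an extension.

\begin{lemma}\label{lem:cover}
Let $\cX$ and $\cY$ be crossed extensions of $\cA$ by $G$ and $K_0$. Suppose the image of $G$ in $\Abr(\cA)$ lies in that of $K_0$. Then there are a finite group $K$, a homomorphism $a\colon K\to K_0$ and a surjection $b\colon K\to G$ with $a^*\cY\simeq b^*\cX$.
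\end{lemma}
\begin{proof}
Let $K_1$ be the fiber product of $K_0$ and $G$ over $\Abr(\cA)$. It surjects onto $G$. The two pullbacks give maps $BK_1\to B\mathrm{Pic}(\cA)$ that agree on $\pi_1$. The first obstruction to a homotopy between them lies in $H^2(K_1,\mathrm{Inv}(\cA))$. By Lemma \ref{lem:kill} it vanishes on a finite group $K_2$ mapping onto $K_1$. Choose a homotopy on the $2$-skeleton of $BK_2$. The only remaining obstruction lies in $H^3(K_2,\C^\times)$, and it vanishes on a finite group $K$ mapping onto $K_2$. Now apply (C3).
\end{proof}

\begin{lemma}\label{lem:faithful}
Let $V$ be positive and strongly rational, let $K_0\le\Aut(V)$ be finite, and let $a\colon K\to K_0$ be a homomorphism. There are a unimodular lattice $\Lambda$ and a faithful action of $K$ on $\widetilde V=V\otimes V_\Lambda$ such that $\cY(\widetilde V,K)\simeq a^*\cY(V,K_0)$ and $\widetilde V^K$ is positive.
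\end{lemma}
\begin{proof}
Let $K$ act on $U=V_{E_8}^{\otimes|K|}$ by the regular permutation of the factors. As $U$ is holomorphic, $\cY(U,K)$ is a crossed extension of $\mathrm{Vec}$, with some class $\omega\in H^3(K,\C^\times)$. Let $n$ be a positive multiple of $|K|$ and put $V_\Lambda=U^{\otimes n}$. Let $K$ act on $\widetilde V$ through $a$ on the first factor and diagonally on the others. By \eqref{eq:compat} and (C3), $\cY(\widetilde V,K)$ is $a^*\cY(V,K_0)$ twisted by $\omega^n$. This class is trivial, because $|K|$ annihilates $H^3(K,\C^\times)$.

By Theorem \ref{thm:orb}, every irreducible $\widetilde V^K$-module lies in an irreducible $k$-twisted module $M\otimes N_k^{\otimes n}$ for some $k\in K$. Here $M$ is one of finitely many twisted $V$-modules and $N_k$ is the irreducible $k$-twisted $U$-module. A cycle of length $r$ contributes $\frac13(r-\frac1r)$ to the conformal weight of $N_k$ \cite{BDM02}. So this weight is at least $\frac12$ when $k\neq1$. For large $n$, all weights in the sectors $k\ne1$ are therefore positive. In the sector $k=1$, the only vectors of nonpositive weight are the multiples of the vacuum, because $V$ is positive.
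\end{proof}

\begin{lemma}\label{lem:descent}
Let $\cX$ be a $G$-crossed extension of $\cA$ and let $b\colon K\to G$ be surjective. Then $\cE=(b^*\cX)^K$ contains a connected \'etale algebra $B$ with $\cE^0_B\simeq\cX^G$.
\end{lemma}
\begin{proof}
Put $N=\ker b$. For $X=\bigoplus_gX_g\in\cX^G$, let $P(X)$ be the object of $b^*\cX$ whose component of degree $k$ is $X_{b(k)}$. Make it $K$-equivariant by using the equivariant structure of $X$ and conjugating the degrees. The inclusions
\[
X_{b(k)}\otimes Y_{b(l)}\longrightarrow(X\otimes Y)_{b(kl)},
\]
taken from bidegree $(k,l)$ to degree $kl$, make $P\colon\cX^G\to\cE$ lax monoidal. The braiding of $\cE$ is that of $\cX^G$ together with the change of degrees $(k,l)\mapsto(klk^{-1},k)$. This change preserves the product $kl$, so $P$ is braided.

Consequently $B=P(\one)$ is a commutative algebra, and each $P(X)$ is a local $B$-module. The algebra $B$ is the group algebra of $N$, graded by $N$, with $K$ acting by conjugation. It is connected and separable, of dimension $|N|$. After forgetting equivariance, a set-theoretic section of $b$ exhibits $P(X)$ as a free $B$-module. It follows that $P(X)\otimes_BP(Y)\to P(X\otimes Y)$ is an isomorphism. Thus $P$ defines a braided tensor functor $\cX^G\to\cE_B^0$. Since
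\[
\dim\cE_B^0=|K|^2\dim\cA/|N|^2=\dim\cX^G,
\]
it is an equivalence by (C1).
\end{proof}

\begin{theorem}\label{thm:gauge}
Let $V$ be positive and strongly rational. Let $\cX$ be a $G$-crossed extension of $\Rep V$ such that the class of each $g\in G$ in $\Abr(\Rep V)$ is induced by an automorphism of $V$. Then there are a unimodular lattice $\Lambda$, a finite group $K\le\Aut(V\otimes V_\Lambda)$ and a positive strongly rational conformal extension $W$ of $(V\otimes V_\Lambda)^K$ with
\[
\Rep W\simeq\cX^G.
\]
Moreover, $W=V'^{\,G}$ for a positive strongly rational $V'$ with $\cY(V',G)\simeq\cX$.
\end{theorem}
\begin{proof}
The group $\Aut(V)$ is a linear algebraic group \cite{DG02}, so it has a finite subgroup $K_0$ meeting every connected component \cite[Lemme 5.11]{BS64}. The identity component is generated by divisible subgroups, so it maps trivially to the finite group $\Abr(\Rep V)$. Hence the image of $K_0$ contains that of $G$.

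Apply Lemma \ref{lem:cover} to $\cX$ and $\cY=\cY(V,K_0)$, and then apply Lemma \ref{lem:faithful}. We get a positive strongly rational $\widetilde V^K$ with
\[
\Rep\widetilde V^K\simeq(a^*\cY)^K\simeq(b^*\cX)^K.
\]
Let $W$ be its extension by the algebra $B$ of Lemma \ref{lem:descent}. By Theorem \ref{thm:ext}, $W$ has the required properties.

Finally, let $V'$ be the extension of $W$ by $\Fun(G)\in\Rep G\subseteq\Rep W$. The group $G$ acts faithfully on $V'$ with fixed points $W$. By Theorem \ref{thm:orb} and (C2), both $\cY(V',G)$ and $\cX$ are the category of $\Fun(G)$-modules in $\Rep W$.
\end{proof}

In particular, the fusion rules of every such $\cX$ are twisted fusion rules of a vertex operator algebra. We can now state the first main result.

\begin{theorem}\label{thm:core}
Let $\cC$ be a positive modular category with core $(\cA,\Gamma)$. The following are equivalent.
\begin{enumerate}
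\item $\cC\simeq\Rep W$ for a positive strongly rational $W$.
\item There are a positive strongly rational $V$ and a braided equivalence $\Rep V\simeq\cA$ under which every element of $\Gamma$ is induced by an automorphism of $V$.
\end{enumerate}
In particular, of two positive modular categories with equivalent cores, either both are realized in this way or neither is.
\end{theorem}
\begin{proof}
Write $\cC=\cX^G$ with $\Rep G$ maximal Tannakian. Theorem \ref{thm:gauge} shows that (2) implies (1). Given (1), let $V$ be the extension of $W$ by $\Fun(G)$. By Theorem \ref{thm:ext}, $\Rep V\simeq\cA$, and the action of $G$ on $V$ induces $\Gamma$.
\end{proof}

\section{Modular categories of lattice orbifolds}\label{sec:lattice}

\begin{definition}
A vertex operator algebra $W$ is \emph{of lattice type} if it is simple, of CFT type, and contains $V_L^K$ with the same conformal vector, for some lattice $L$ and some finite $K\le\Aut(V_L)$. A positive modular category is of lattice type if it is equivalent to $\Rep W$ for such a $W$.
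\end{definition}

By Theorem \ref{thm:ext}, such a $W$ is positive and strongly rational. The class contains all lattice orbifolds, including permutation orbifolds, and the moonshine module. The extension $W\supseteq V_L^K$ may involve twisted sectors, so we must follow the core through an arbitrary \'etale algebra.

Let $\cY$ be a $K$-crossed extension of $\cA$ and let $B$ be a connected \'etale algebra in $\cE=\cY^K$. Write $\overline B=\bigoplus_kB_k$ for the underlying algebra in $\cY$.

\begin{lemma}\label{lem:survive}
Suppose $B\cap\Rep K=\one$, and let $N$ be a normal subgroup of $K$ with $B_k=0$ for $k\notin N$. Then $\cE_B^0$ is the equivariantization of a $K/N$-crossed extension of
\[
\cA'=\big((\cY|_N)^N\big)^0_{\overline B}\,,
\]
and the action on $\cA'$ is inherited from the action of $K$ on $\cY$.
\end{lemma}
\begin{proof}
By (C2), $\Rep(K/N)$ centralizes $B$. So $x\otimes B$ is a local module for every $x\in\Rep(K/N)$. Since $B\cap\Rep K=\one$, we have
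\[
\Hom_B(x\otimes B,y\otimes B)=\Hom(y^*\otimes x,B)=\Hom(x,y).
\]
Thus $\Rep(K/N)$ embeds in $\cE^0_B$ as a Tannakian subcategory, with regular algebra $\Fun(K/N)\otimes B$. Compute the local modules over this algebra by passing first to $\Fun(K/N)$ and then to $B$. The result is $\cA'$, by (C1) and \eqref{eq:subgroup}.
\end{proof}

\begin{proposition}\label{prop:condense}
Suppose $\cA=\cC(D)$ is pointed. There are a subgroup $H\le K$ and a reduction $A$ of the $H$-metric group $D$ such that the core of $\cE_B^0$ consists of $\cC(A)$ and the image of $H$ in $O(A)$.
\end{proposition}
\begin{proof}
We use induction on $|K|\cdot|D|$. The category $\cE$ has integer dimension, so we may regard it as positive.

First, $B\cap\Rep K=\Fun(K/H)$ for some subgroup $H$. If $H\ne K$, then by (C1) and \eqref{eq:subgroup} we may replace $\cE$ by $(\cY|_H)^H$ and use induction. So assume $B\cap\Rep K=\one$. Equivalently, $\Hom_{\cY}(\one,\overline B)=\C$.

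Next, $B'=B\cap\cA^K$ is connected \'etale, with underlying algebra $B_1$. This is a connected \'etale algebra in $\cC(D)$, so $B_1=\C[I]$ for a $K$-invariant isotropic subgroup $I$. Apply Lemma \ref{lem:survive} to $B'$ with $N=1$. It shows that $\cE^0_{B'}$ is the equivariantization of a $K$-crossed extension of $\cC(I^\perp/I)$, with the induced action. If $I\neq0$, we again use induction. So assume $B_1=\one$.

Let $N=\{k\mid B_k\neq0\}$. Take $k\in N$ and a simple subobject $X\subseteq B_k$. Right $\overline B$-modules in $\cY$ form a semisimple category. The modules $\overline B$ and $X\otimes\overline B$ are simple, because
\[
\End_{\overline B}(\overline B)=\C,\qquad \End_{\overline B}(X\otimes\overline B)=\Hom(X,X\otimes B_1)=\C.
\]
The multiplication $X\otimes\overline B\to\overline B$ is nonzero, so it is an isomorphism. Comparing components gives $X=B_k$ and $B_k\otimes B_l\cong B_{kl}$ for all $l$. Hence $N$ is a subgroup and each $B_k$ with $k\in N$ is invertible. So $\dim B=|N|$. The subgroup $N$ is normal, because $B$ is equivariant.

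Let $\cA'$ be as in Lemma \ref{lem:survive}, and let $F\colon\cA'\to\cA$ take a module $Y$ to its component $Y_1$ of degree $1$. The multiplications $B_k\otimes B_l\to B_{kl}$ are isomorphisms for $k,l\in N$. So every $\overline B$-module $Y$ in $\cY|_N$ is isomorphic to $Y_1\otimes\overline B$, and the natural map
\[
Y_1\otimes Y_1'\longrightarrow(Y\otimes_{\overline B}Y')_1
\]
is an isomorphism. Thus $F$ is a tensor functor. The braiding of local modules is induced by that of $Y\otimes Y'$, which on the summand $Y_1\otimes Y'_1$ is the braiding of $\cA$. Hence $F$ is braided. Since $\dim\cA'=|N|^2|D|/|N|^2=\dim\cA$, it is an equivalence by (C1). It visibly commutes with the action of $K$ on objects.

Therefore $\cE_B^0$ is the equivariantization of a $K/N$-crossed extension of $\cC(D)$, and $K/N$ has the same image in $O(D)$ as $K$. Lemma \ref{lem:pointedcore} finishes the proof.
\end{proof}

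This gives the second main result.

\begin{theorem}\label{thm:lattice}
A positive modular category is of lattice type if and only if its core is $(\cC(A),\Gamma)$ for a definite $\Gamma$-metric group $A$.
\end{theorem}
\begin{proof}
Suppose the core has this form, and let $L$ be a lattice showing that $A$ is definite. Every element of $\Gamma$ is induced by an automorphism of $V_L$. Theorem \ref{thm:gauge} realizes the category by an extension of $V_{L\oplus\Lambda}^K$.

Conversely, let $W\supseteq V_L^K$ be of lattice type. By Theorems \ref{thm:orb} and \ref{thm:ext}, $\Rep W\simeq(\cY(V_L,K)^K)_B^0$ for a connected \'etale algebra $B$. By Proposition \ref{prop:condense}, the core of $\Rep W$ is a reduction of $D(L)$ with the action of a subgroup $H\le K$. Every element of $H$ acts on $D(L)$ as an isometry of $L$ does. So this reduction is definite, by Lemma \ref{lem:closure}.
\end{proof}

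\section{Definite metric groups and the obstruction}\label{sec:arith}

\subsection{Groups of odd order}
In this subsection $\Gamma$ has odd order. A simple finite $\Z\Gamma$-module $S$ is \emph{self-dual} if $S\cong\Hom(S,\Q/\Z)$. Let $\mathcal S(\Gamma)$ be the set of classes of self-dual simple modules with nontrivial action. For a $\Gamma$-metric group $A$, put
\[
\pi(A)=\sum_{S\in\mathcal S(\Gamma)}[A:S]\,S\ \in\ \F_2[\mathcal S(\Gamma)],
\]
where $[A:S]$ is the composition multiplicity. Since $A/I^\perp$ is dual to $I$, the vector $\pi(A)$ is unchanged by reduction.

\begin{lemma}\label{lem:structure}
\begin{enumerate}
\item Up to equivariant isometry, a module $S\in\mathcal S(\Gamma)$ has at most one invariant nondegenerate quadratic form.
\item An anisotropic $A$ is the orthogonal sum of a metric group with trivial action and of one copy of each $S$ occurring in $\pi(A)$.
\item If $A$ is anisotropic and $\pi(A)=\pi(A')$ for a definite $A'$, then $A$ is definite.
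\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $\beta$ be the bilinear form of one such quadratic form. Taking adjoints defines an involution $\lambda\mapsto\bar\lambda$ of the finite field $E=\End_\Gamma(S)$. If it were trivial, $S$ would be a nontrivial self-dual absolutely simple $E\Gamma$-module. A group of odd order has no such module, by Brauer's permutation lemma, since only the identity is conjugate to its inverse. So the involution is nontrivial. Any other invariant nondegenerate symmetric form is $\beta(\lambda x,y)$ with $\lambda=\bar\lambda$. Writing $\lambda=\mu\bar\mu$ shows that it is isometric to $\beta$. Two invariant quadratic forms with the same bilinear form differ by an invariant homomorphism $S\to\Q/\Z$, which is zero.

(2) Let $S\subseteq A$ be a simple submodule. If the bilinear form is nonzero on $S$, then $S$ splits off orthogonally. Otherwise $q|_S$ is an invariant homomorphism, and it is nonzero because $A$ is anisotropic. Then $S$ is trivial, and it has order $2$ because $q(-x)=q(x)$. So after splitting off simple submodules repeatedly, we are left with a $2$-group all of whose simple submodules are trivial. As $|\Gamma|$ is odd, $\Gamma$ acts trivially on it. By (1), two isomorphic nontrivial summands would form $(S,q)\oplus(S,-q)$, whose diagonal is isotropic. So each occurs at most once.

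(3) By Lemma \ref{lem:closure} we may take $A'$ anisotropic. Then $A=T\oplus R$ and $A'=T'\oplus R$ by (1) and (2), with trivial action on $T$ and $T'$. The sum $A'\oplus(T',-q)\oplus T$ is definite, and $A$ is a reduction of it.
\end{proof}

\subsection{The invariants $\nu_m$}
Let $n$ be an odd positive integer and $p$ a prime divisor of $n$. Write $n=p^an'$ with $p\nmid n'$. We call $p$ \emph{removable} from $n$ if $-1$ is a power of $p$ modulo $n'$, which is automatic when $n'=1$. \emph{Removing} $p$ means replacing $n$ by $n'$. Removing primes for as long as possible leads to an integer $n^\flat$ that does not depend on the choices (Lemma \ref{lem:flat}). We call $m$ \emph{reduced} if $m=m^\flat>1$. For example, $39$ is reduced, since the powers of $3$ modulo $13$ are $1,3,9$ and $13\equiv1\pmod 3$.

Let $\gamma$ have odd order. A simple finite $\Z\langle\gamma\rangle$-module is a finite field $S=\F_p(\gamma)$. We write $n(S)$ for the order of $\gamma$ on $S$, which is prime to $p$. The module is self-dual exactly when $-1$ is a power of $p$ modulo $n(S)$. If $S$ is self-dual and nontrivial, then $|S|=p^{2f}$ and $\gamma^{p^f}=\gamma^{-1}$ in $S$. By Lemma \ref{lem:structure}(1), its invariant quadratic form is $q(x)=\frac1p\Tr_{\F_{p^f}/\F_p}(x^{1+p^f})$, up to isometry. Each nonzero element of $\F_{p^f}$ is the norm of $p^f+1$ elements, so
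\begin{equation}\label{eq:minus}
\tau(S)=p^{-f}\big(1-(p^f+1)\big)=-1.
\end{equation}

\begin{definition}
Let $\gamma$ be an isometry of odd order of a metric group $A$, and let $m$ be reduced. Define $\nu_m(A,\gamma)\in\Z/2$ to be the number of self-dual composition factors $S$ of the $\Z\langle\gamma\rangle$-module $A$ with $n(S)^\flat=m$, counted with multiplicity.
\end{definition}

The invariant $\nu_m$ is additive in orthogonal sums and unchanged by reduction.

\begin{proposition}\label{prop:necessary}
Let $A$ be a definite $\Gamma$-metric group, with $\Gamma$ of any order. Then $\nu_m(A,\gamma)=0$ for every $\gamma\in\Gamma$ of odd order and every reduced $m$.
\end{proposition}
\begin{proof}
Let $A=D(L)$ and let $g\in O(L)$ induce $\gamma$. Replacing $g$ by its odd part, we may assume that $g$ has odd order. Let $L_d\subseteq L$ be the kernel of $\Phi_d(g)$, where $\Phi_d$ is the $d$-th cyclotomic polynomial. The $L_d$ are mutually orthogonal and their sum has finite index in $L$. So $A$ is a reduction of $\bigoplus_dD(L_d)$, and it suffices to treat one $D(L_d)$.

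A composition factor $S$ of $D(L_d)$ is a residue field of $\Z[\zeta_d]$. If it has characteristic $p$, then $n(S)$ is the prime-to-$p$ part of $d$. If $S$ is self-dual, then either $p\nmid d$ or $p$ is removable from $d$. In both cases $n(S)^\flat=d^\flat$. So $\nu_m(D(L_d),g)=0$ unless $d^\flat=m$.

Suppose $d^\flat=m$. Then $D(L_d)$ has no trivial composition factor, and $\nu_m$ counts all its self-dual factors. By Lemma \ref{lem:structure}(2) and \eqref{eq:minus},
\[
\tau(D(L_d))=(-1)^{\nu_m(D(L_d),g)}.
\]
The rank of $L_d$ is a multiple of $\varphi(d)$, which is a multiple of $8$ by Lemma \ref{lem:flat}. So the left side is $1$ by \eqref{eq:milgram}.
\end{proof}

The last step is where definiteness is used. For an indefinite lattice, Milgram's formula involves the signature of $L_d$, which need not be divisible by $\varphi(d)$.

\begin{proposition}\label{prop:cyclic}
Let $\gamma$ be an isometry of odd order of $A$, and suppose $A$ is anisotropic as a $\langle\gamma\rangle$-metric group. If $\nu_m(A,\gamma)=0$ for all reduced $m$, then $A$ is definite.
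\end{proposition}
\begin{proof}
Definiteness depends only on the pair $(A,\gamma)$, so we may consider all cyclic groups of odd order at once. Let $\mathcal S$ be the set of all nontrivial self-dual simple modules on which a generator acts with odd order. Let $\Pi\subseteq\F_2[\mathcal S]$ be the set of vectors $\pi(A')$ of definite pairs. It is a subspace, by Lemma \ref{lem:closure}. By Lemma \ref{lem:structure}(3), it is enough to show that $\pi(A)\in\Pi$.

Fix an odd $d\ge3$. Let $E=\Q(\zeta_d)$, with maximal real subfield $E^+$, and write $E=E^+(\sqrt\theta)$. Each prime $\fp$ of $E^+$ that is inert in $E$ gives a module $S_\fp=\Z[\zeta_d]/\fp\in\mathcal S$. Distinct primes give distinct modules. A finite prime ramifies in $E/E^+$ only if $d$ is a prime power. In that case there is exactly one, and its residue field is a trivial module.

Let $T$ consist of two inert primes or, if $d$ is a prime power, of one inert prime and the ramified prime. By \cite[71:19]{OM63}, there is $a\in E^+$ whose Hilbert symbol $(a,\theta)_v$ equals $-1$ exactly at the places $v\in T$. Multiplying by a square, we may take $a$ integral. Then $a$ is totally positive, and for inert $\fp$ the valuation $v_\fp(a)$ is odd exactly when $\fp\in T$.

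Let $L(a)$ be $\Z[\zeta_d]$ with the form $\Tr_{E/\Q}(ax\bar y)$. It is even and positive definite, and $\zeta_d$ acts as an isometry. As a module, $D(L(a))\cong\Z[\zeta_d]/a\mathfrak D$, where $\mathfrak D$ is the different. So $S_\fp$ has multiplicity $v_\fp(a)+2v_\fp(\mathfrak D)$ in $D(L(a))\oplus D(L(1))$. The factors at split primes are not self-dual. We conclude that
\begin{equation}\label{eq:relations}
S_\fp+S_{\fp'}\in\Pi\ \text{ for all inert }\fp,\fp',\qquad S_\fp\in\Pi\ \text{ if $d$ is a prime power}.
\end{equation}

Every $S\in\mathcal S$ with $n(S)=d$ is some $S_\fp$. Such modules exist, since there are primes $p\equiv-1\pmod d$. By \eqref{eq:relations} they all have the same class $[d]$ modulo $\Pi$, and $[d]=0$ if $d$ is a prime power. Now let $p$ be removable from $d=p^ad'$, with $d'>1$. Complex conjugation then lies in the decomposition group of $p$ but not in its inertia group. So the primes $\fp$ above $p$ are inert, and $n(S_\fp)=d'$. Hence $[d]=[d']$.

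It follows that $[d]=[d^\flat]$ if $d^\flat>1$. If $d^\flat=1$, the removal process passes through a prime power, so $[d]=0$. Therefore $\pi(A)\equiv\sum_m\nu_m(A,\gamma)[m]=0$ modulo $\Pi$.
\end{proof}

Our third main result is the following.

\begin{theorem}\label{thm:odd}
Let $\cC$ be a positive modular category with pointed core $(\cC(A),\Gamma)$, and suppose that $|\Gamma|$ is odd. Then $\cC$ is of lattice type if and only if $\nu_m(A,\gamma)=0$ for all $\gamma\in\Gamma$ and all reduced $m$.
\end{theorem}
\begin{proof}
Necessity follows from Theorem \ref{thm:lattice} and Proposition \ref{prop:necessary}.

Suppose the invariants vanish. The $\Gamma$-metric group $A$ is anisotropic, by Lemma \ref{lem:pointedcore}. For each cyclic subgroup $C\le\Gamma$, choose an anisotropic reduction $A_C$ of $\Res_CA$. It is definite, by Proposition \ref{prop:cyclic}.

By Artin's induction theorem there are integers $a_C$ with $|\Gamma|\cdot1=\sum_Ca_C\Ind_C^\Gamma1$ as characters. Reduce this identity modulo each prime $p$ and tensor it with the composition factors of $A$ of characteristic $p$. In the Grothendieck group of finite $\Z\Gamma$-modules we obtain
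\[
|\Gamma|\,[A]=\sum_Ca_C\,[\Ind_C^\Gamma\Res_CA].
\]
Now $|\Gamma|$ is odd, and $\Ind_C^\Gamma A_C$ is a reduction of $\Ind_C^\Gamma\Res_CA$. Hence
\[
\pi(A)=\pi\Big(\bigoplus_{a_C\text{ odd}}\Ind_C^\Gamma A_C\Big).
\]
The sum on the right is definite by Lemma \ref{lem:closure}. So $A$ is definite by Lemma \ref{lem:structure}(3), and Theorem \ref{thm:lattice} applies.
\end{proof}

\subsection{Applications}
By \cite{Na18}, the core of a weakly group-theoretical braided fusion category is pointed, or is the product of a pointed category and an Ising category.

\begin{corollary}\label{cor:odd}
Theorem \ref{thm:odd} applies to every positive weakly group-theoretical modular category of odd dimension. In particular, every positive modular category of odd dimension $p^aq^b$, with $p$ and $q$ prime, is the module category of a strongly rational vertex operator algebra of lattice type.
\end{corollary}
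\begin{proof}
We have $\dim\cC=|G|^2\dim\cA$, and an Ising category has dimension $4$. So in odd dimension the core is pointed and $|\Gamma|$ is odd. A fusion category of dimension $p^aq^b$ is solvable, hence weakly group-theoretical \cite{ENO11}. Let $S$ be a composition factor of $A$ under some $\gamma\in\Gamma$, say of characteristic $p$. Then $n(S)$ divides $|G|$ and is prime to $p$, so it is a power of $q$. Thus $n(S)^\flat=1$, and all $\nu_m$ vanish.
\end{proof}

\begin{theorem}\label{thm:example}
Let $\ell\equiv-1\pmod{39}$ be a prime, for example $\ell=233$. There is an integral, solvable, unitary modular category of dimension $(39\ell)^2$ that is not the module category of any simple conformal extension of CFT type of any finite orbifold of a lattice vertex operator algebra.
\end{theorem}
\begin{proof}
Let $A=\F_{\ell^2}$ with $q(x)=x^{\ell+1}/\ell$. This form has no nonzero isotropic vector. The elements of norm one form a cyclic group of order $\ell+1$. Let $\gamma$ be multiplication by one of order $39$, and put $G=\langle\gamma\rangle$. The obstructions to the existence of a $G$-crossed extension $\cX$ of $\cC(A)$ with this action lie in $H^3(G,A)$ and $H^4(G,\C^\times)$ \cite{ENO10}. The first group vanishes because $\ell\nmid39$, and the second because $G$ is cyclic.

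Put $\cC=\cX^G$. It is nondegenerate of dimension $(39\ell)^2$, and it is solvable by construction. Each $g\ne1$ fixes only $0\in A$, so $\cX_g$ has a single simple object, of dimension $\ell$. Hence the simple objects of $\cC$ have dimensions $1$, $39$ and $\ell$. With its positive ribbon structure, $\cC$ is a unitary modular category \cite{GHR13,G14}.

By Lemma \ref{lem:pointedcore}, the core of $\cC$ is $(\cC(A),G)$. The module $A$ is simple and self-dual, with $n(A)=39$. So $\nu_{39}(A,\gamma)=1$, and $\cC$ is not of lattice type by Theorem \ref{thm:odd}.
\end{proof}

\begin{remark}
For $\ell=233$, the category $\cC$ has $39$ simple objects of dimension $1$, $1392$ of dimension $39$ and $1482$ of dimension $233$. Gauging only the subgroup of order $3$, or only that of order $13$, gives categories of lattice type, by Theorem \ref{thm:odd}. The Drinfeld center of $\cX$ is $\cC\boxtimes\cC(A,-q)$ \cite[\S3]{DMNO13}, and it has the same invariant $\nu_{39}$ as $\cC$. So the obstruction also occurs for centers of solvable fusion categories.
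\end{remark}

\begin{remark}
Theorem \ref{thm:core} turns this example into a concrete test of the reconstruction conjecture. The category $\cC$ is realized by a positive strongly rational vertex operator algebra if and only if there is one with module category $\cC(\F_{233^2})$ and an automorphism permuting its irreducible modules by $\gamma$. We do not know whether such an algebra exists.
\end{remark}

\section{Appendix}
Here we prove the two elementary lemmas used above.

\begin{lemma}\label{lem:kill}
Let $\alpha\in H^2(K,M)$ for a finite $K$-module $M$, or let $\alpha\in H^3(K,\C^\times)$. There is a surjection $K'\to K$ from a finite group along which $\alpha$ pulls back to zero.
\end{lemma}
\begin{proof}
In the first case, take the extension of $K$ by $M$ defined by $\alpha$. In the second case, $|K|$ annihilates $\alpha$, so $\alpha$ comes from a class $\alpha'\in H^3(K,\mu)$, where $\mu$ is the group of $|K|$-th roots of unity. Embed $\mu$ in the coinduced module $\Fun(K,\mu)$, with finite quotient $M$. The coinduced module has no higher cohomology, so $\alpha'=\delta\beta$ for some $\beta\in H^2(K,M)$. The connecting map $\delta$ commutes with pullback. So a cover that kills $\beta$ also kills $\alpha$.
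\end{proof}

\begin{lemma}\label{lem:flat}
For odd $n$, the integer $n^\flat$ does not depend on the order in which primes are removed. If $n^\flat>1$, then $8$ divides $\varphi(n)$.
\end{lemma}
\begin{proof}
Suppose $p\mid m\mid n$ and $p$ is removable from $n$. Then $p$ is removable from $m$. So if $m$ is the end result of one sequence of removals, no other sequence can remove a prime dividing $m$. Hence $m$ divides every end result, and by symmetry all end results agree.

Let $m=n^\flat>1$. It has at least two prime divisors, since a prime is removable from each of its powers. If $8\nmid\varphi(m)$, then $m=p^aq^b$ with $p\equiv q\equiv3\pmod4$. By quadratic reciprocity, one of these primes, say $p$, is a nonresidue modulo the other. The group $(\Z/q^b)^\times$ is cyclic, so $p^{\varphi(q^b)/2}\equiv-1\pmod{q^b}$. Then $p$ is removable from $m$, a contradiction. So $8\mid\varphi(m)$, and $\varphi(m)\mid\varphi(n)$.
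\end{proof}

\end{document}
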